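\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Claim}[thm]{Claim}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\CH}{\mathrm{CH}}

\begin{document}

\title[Non-Algebraic Hodge Classes on Cubics]{Non-Algebraic Integral Hodge Classes on Smooth Cubic Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The integral Hodge conjecture holds for cubic fourfolds, by a theorem of Voisin. We show that in every even dimension $n\geq 8$ it fails in the middle cohomology of some smooth cubic hypersurface. The counterexamples are built from a smooth cubic fivefold $Y$ and a map from an elliptic curve to the intermediate Jacobian of $Y$ which is not the Abel-Jacobi map of any family of $2$-cycles.
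\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec-intro}

Let $X\subset\PP^{n+1}$ be a smooth cubic hypersurface of even dimension $n$. The question we take up here is whether every integral Hodge class in $H^n(X,\ZZ)$ is the class of an algebraic cycle.

For $n=2$ the answer is yes. For $n=4$ it is also yes, by a theorem of Voisin \cite[theorem 18]{V07} which refines the rational statement of Zucker \cite{Z}, and it is worth recalling why. A primitive Hodge class on a cubic fourfold gives a section of the family of intermediate Jacobians of a pencil of hyperplane sections. For a general cubic threefold, the Abel-Jacobi map on the space of elliptic quintics is dominant, and its general fiber is birational to $\PP^5$ \cite{MT,IM}. The section can therefore be lifted to a family of curves, and these curves sweep out a surface which accounts for the given class.

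One might hope that cubics of higher dimension behave in the same way. A smooth cubic fivefold $Y$, in particular, looks very much like a cubic threefold. Its intermediate Jacobian $J(Y)$ is an abelian variety, and the Abel-Jacobi map identifies the Chow group of algebraically trivial $2$-cycles with $J(Y)$ \cite{FT} (see also \cite{Co}). Thus each point of $J(Y)$ comes from a cycle. What the argument above needs, however, is that these cycles can be chosen in a family as the point moves along a curve. This turns out to be false, and its failure leads to our main result.

\begin{thm}\label{mainthm}
For every even $n\geq 8$ there is a smooth complex cubic hypersurface $X\subset\PP^{n+1}$ with a primitive Hodge class in $H^n(X,\ZZ)$ of which no odd multiple is algebraic. If $n=8+2k$, then $X$ can be chosen so that the group of integral Hodge classes of degree $n$ modulo algebraic classes has a subquotient $(\ZZ/2)^{2^k}$.
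\end{thm}

Together with Voisin's theorem, this decides the question in every even dimension except $n=6$, which we leave open. Our classes do have nonzero algebraic multiples, so they say nothing against the rational Hodge conjecture. The hypersurfaces have equations
$$F(x_0,\dots,x_6)+G(y_0,y_1,y_2)+z_1^3+\dots+z_{2k}^3=0,$$
where $F$ and $G$ define the fivefold and the plane cubic curve of the next theorem.

\begin{thm}\label{thm-five}
There are a smooth cubic fivefold $Y$, an elliptic curve $E$ and a homomorphism $f:E\to J(Y)$ such that no odd multiple of the associated Hodge class $[f]\in H^6(E\times Y,\ZZ)$ is algebraic.
\end{thm}

It follows that this $Y$ carries no family of $2$-cycles whose Abel-Jacobi map is surjective with rationally connected general fiber, and that a very general cubic fivefold has no universal cycle of codimension $3$ (corollary \ref{cor-five}).

The proof runs as follows. Starting from the Segre cubic fivefold, we find a cubic $Y_0$ with $21$ nodes whose vanishing cycles span a lattice which is not saturated: there is a class $\lambda$ outside this lattice with $2\lambda$ inside it. Since $21$ is also the dimension of the intermediate Jacobian, the periods near $Y_0$ are easy to control. We smooth $Y_0$ in such a way that a degenerating elliptic curve maps to the intermediate Jacobian, with its vanishing cycle going to $\lambda$. If this map came from a cycle, then $\lambda$ would have to vanish in the homology of $Y_0$, and it does not.

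Several of the ingredients are due to others. Degeneration as a way of disproving the integral Hodge conjecture goes back to Koll\'ar \cite{K}, whose examples are curve classes on threefold hypersurfaces of large degree. The device of letting an elliptic factor acquire a node is due to Benoist and Ottem \cite{BO}, and is related to an argument of Gabber (see \cite{CT}, and \cite{Sh} for an extension). There the other factor is fixed and has torsion in its cohomology. Here both factors have torsion-free cohomology, and they must degenerate together. Torsion in the homology of a nodal degeneration was used by Voisin \cite{V15} to show that certain unirational threefolds have no universal cycle of codimension $2$. The vanishing cycles of the Segre cubic \emph{threefold} were determined by Gwena \cite{Gw}, and are central to the work of Engel, de Gaay Fortman and Schreieder \cite{EGS}. In that case every set of vanishing cycles spans a saturated lattice \cite[proposition 9.3]{EGS}, and our starting point is that the fivefold behaves differently. Finally, the passage from a product of hypersurfaces to a single hypersurface is a form of the inductive construction of Shioda and Katsura \cite{SK}. We know of no earlier example of a non-algebraic integral Hodge class in the middle cohomology of a smooth cubic.

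\subsection{Notation}

We work over $\CC$, and homology and cohomology have integer coefficients. A class is \emph{algebraic} if it is an integral combination of classes of subvarieties. On a smooth projective variety we identify homology with cohomology by Poincar\'e duality. For a smooth hypersurface $X\subset\PP^{n+1}$ with $n\geq 0$, the primitive cohomology $H^n(X)_0$ is the kernel of the Gysin map $H^n(X)\to H^{n+2}(\PP^{n+1})$. We write $\Delta$ for a disc around $0\in\CC$ and $\Delta^*$ for the punctured disc. \emph{Very general} means outside a countable union of proper closed analytic subsets.

\section{Review of Abel-Jacobi Maps and Specialization}\label{sec-rev}

\subsection{Abel-Jacobi Maps of Cubic Fivefolds}

A general reference for this section is \cite{Vbook}. Let $Y\subset\PP^6$ be a smooth cubic. The group $H_5(Y)$ is free of rank $42$, with a unimodular skew-symmetric intersection form $\langle\ ,\ \rangle$. We have $H^5(Y,\CC)=H^{3,2}\oplus H^{2,3}$, and
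$$J(Y)=H^{3,2}(Y)^*/H_5(Y)$$
is an abelian variety of dimension $21$. The even cohomology of $Y$ has a self-dual basis of algebraic classes, namely $1,h,h^2$ and the classes of a plane, a line and a point. Here $h$ is the hyperplane class.

Let $B$ be smooth, projective and connected. A cycle $\Gamma\in\CH^3(B\times Y)$ determines an Abel-Jacobi map $u_\Gamma:B\to J(Y)$, well defined up to translation. The map which $u_\Gamma$ induces on $H_1$ is the K\"unneth component of $[\Gamma]$ in
$$H^1(B)\otimes H^5(Y)=\mathrm{Hom}(H_1(B),H_5(Y)).$$
The other K\"unneth components of $[\Gamma]$ are algebraic, because of the self-dual basis above, and so this one is algebraic too.

If $B$ is an abelian variety and $f:B\to J(Y)$ is a homomorphism, then $f_*:H_1(B)\to H_5(Y)$ defines a Hodge class $[f]\in H^1(B)\otimes H^5(Y)$. By the last paragraph, $[f]$ is algebraic if and only if $f$ is an Abel-Jacobi map. A cycle on $J(Y)\times Y$ whose Abel-Jacobi map is the identity is called a \emph{universal cycle}.

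The argument for the following lemma is Voisin's, cf.\ \cite{V13}.

\begin{lem}\label{lem-rc}
Suppose that some Abel-Jacobi map $u_\Gamma:B\to J(Y)$ is surjective with rationally connected general fiber. Then $[f]$ is algebraic for every homomorphism $f$ from an elliptic curve $E$ to $J(Y)$.
\end{lem}

\begin{proof}
A general translate of $f$ meets the open set over which the fibers of $u_\Gamma$ are smooth and rationally connected. A proper family over a smooth curve with rationally connected general fiber has a section \cite{GHS}, so this translate lifts to a morphism $g:E\to B$. Then $f$ is the Abel-Jacobi map of $(g\times 1)^*\Gamma$.
\end{proof}

\subsection{Two Facts on Degenerations}

The first fact is the usual specialization argument, which we need over an analytic base.

\begin{lem}\label{lem-spec}
Let $T$ be an irreducible analytic space and let $W\subset\PP^N\times T$ be a closed analytic subspace which is smooth over the complement $T^*$ of a proper closed analytic subset of $T$. Let $\xi$ be a section over $T^*$ of the local system $H_{2d}(W_t)$. Then one of the following holds.
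\begin{enumerate}
\item The class $\xi_t$ is not algebraic for very general $t$.
\item For each $o\in T$ there are a holomorphic map $g:\Delta\to T$, with $g(0)=o$ and $g(\Delta^*)\subset T^*$, and a $d$-cycle on $W_o$ which is homologous in $W\times_T\Delta$ to $\xi_{g(v)}$ for all $v\in\Delta^*$. In particular $\xi_o$ is algebraic for every $o\in T^*$.
\end{enumerate}
\end{lem}

\begin{proof}
Tuples $(Z_1,\dots,Z_r)$ of $d$-dimensional subschemes of a fiber of $W$, with given Hilbert polynomials, are parametrized by an analytic space which is proper over $T$. Together these spaces have countably many irreducible components, and each component has closed analytic image in $T$. So if (1) fails, there are integers $n_i$ and a component $M$ which surjects onto $T$, such that $\sum n_i[Z_i]=\xi$ at some point of $M$ over $T^*$. The preimage of $T^*$ in $M$ is connected, and both sides are locally constant on it. Hence the equality holds on all of this preimage.

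Choose a disc $\Delta\to M$ whose center lies over $o$ and whose other points lie over $T^*$. The $Z_i$ give flat proper families over $\Delta$, and the fibers of such a family are homologous in its total space. This gives (2).
\end{proof}

The second fact comes from Picard-Lefschetz theory. Let $\cX\to\Delta$ be a flat projective family of $n$-dimensional varieties, $n\geq 1$, which is smooth over $\Delta^*$ and whose central fiber has only nodes. After shrinking $\Delta$, the space $\cX$ has the homotopy type of a smooth fiber $X_u$ with one $(n+1)$-cell attached along each vanishing sphere. Therefore
\begin{equation}\label{eq-van}
H_n(\cX)=H_n(X_u)/(\text{the span of the vanishing cycles}).
\end{equation}
The total space $\cX$ need not be smooth for this.

\section{The Segre Cubic Fivefold}\label{sec-segre}

In this section we determine the relations among the vanishing cycles of the Segre cubic fivefold. We then pick out $21$ independent vanishing cycles whose span is not saturated.

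\subsection{The Nodes}

Take variables $x_i$ indexed by $\ZZ/7\cup\{\infty\}$. Let $\PP^6$ be the hyperplane $\sum x_i=0$, and let $F_0=\sum x_i^3$. The cubic $F_0=0$ in $\PP^6$ is singular exactly where all the $x_i^2$ are equal. So its singular points lie in the chart $x_\infty=1$, and they are the $35$ points $p_A$, indexed by the $3$-element subsets $A\subset\ZZ/7$, with
$$x_i(p_A)=1\ \ (i\in A),\qquad x_i(p_A)=-1\ \ (i\in\ZZ/7-A).$$
We call such a subset a \emph{triple}. The Hessian of $F_0$ at $p_A$ is a multiple of the restriction of $\sum_{i\in\ZZ/7}x_i(p_A)z_i^2$ to the hyperplane $\sum z_i=0$. This is nondegenerate because $\sum_{i\in\ZZ/7}x_i(p_A)^{-1}=-1\neq 0$. Thus each $p_A$ is a node.

For $i\in\ZZ/7$ put $y_i=(x_i+x_\infty)/2$, so that $y_i(p_A)$ is $1$ if $i\in A$ and $0$ otherwise. Consider the cubics
$$F_0+\sum_A s_A\prod_{i\in A}y_i$$
as functions on the chart $x_\infty=1$. For small $s$ there is a unique critical point near $p_A$. Call its critical value $t_A$. The matrix $(\partial t_A/\partial s_{A'})$ at $s=0$ is the identity, so the $t_A$ are coordinates on a small polydisc $T\subset\CC^{35}$. Write $Y_t=\{F_t=0\}$ for the cubic with parameter $t\in T$. It has one node for each $A$ with $t_A=0$, and no other singularities.

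Let $T^*$ be the locus where all $t_A\neq 0$. For $t\in T^*$ we have vanishing cycles $\delta_A\in H_5(Y_t)$. They are represented by disjoint spheres, so $\langle\delta_A,\delta_{A'}\rangle=0$ for all $A,A'$. The monodromy around $t_A=0$ is
\begin{equation}\label{eq-PL}
x\mapsto x+\epsilon\langle x,\delta_A\rangle\delta_A,
\end{equation}
with a sign $\epsilon$ independent of $A$. In particular each $\delta_A$ is a single-valued section of the local system $H_5(Y_t)$. Let $V\subset H_5(Y_t)$ be the lattice spanned by all the $\delta_A$.

\subsection{Triples and Pairs}

Let $\ZZ^{21}$ be the free abelian group on the $2$-element subsets of $\ZZ/7$. For a triple $A$, let $[A]\in\ZZ^{21}$ be the sum of the three pairs contained in $A$. Let $\cP$ be the set of arithmetic progressions
$$\{x,x+d,x+2d\},\qquad x\in\ZZ/7,\quad d\in\{1,2,4\}.$$

\begin{lem}\label{lem-basis}
The $21$ vectors $[A]$, $A\in\cP$, form a basis of $\QQ^{21}$.
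\end{lem}

\begin{proof}
Translation makes $\QQ^{21}$ a free module over $\QQ[z]/(z^7-1)$ with basis $e_d=\{0,d\}$, $d\in\{1,2,4\}$. We have $[\{0,d,2d\}]=(1+z^d)e_d+e_{2d}$. The determinant of these three vectors is
$$(1+z)(1+z^2)(1+z^4)+1=2+(1+z+\dots+z^6).$$
Its value is $9$ at $z=1$ and $2$ at the other seventh roots of unity. So it is a unit, and the translates of the three vectors form a basis over $\QQ$.
\end{proof}

Every pair lies in exactly three members of $\cP$. Now let $L=\{0,1,3\}$, and let $\cP'\subset\cP$ consist of the six progressions
$$\{3,4,5\},\ \{5,6,0\},\ \{0,2,4\},\ \{4,6,1\},\ \{1,5,2\},\ \{2,6,3\}.$$
Every pair lies in exactly one member of $\cP'\cup\{L\}$: these seven triples are the lines of a Fano plane. Hence
\begin{equation}\label{eq-rel}
\sum_{A\in\cP}[A]=3\Big([L]+\sum_{A\in\cP'}[A]\Big).
\end{equation}

\subsection{The Vanishing Lattice}

\begin{prop}\label{prop-lattice}
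The vanishing cycles can be oriented so that $\delta_A\mapsto[A]$ defines an injective homomorphism $V\to\ZZ^{21}$.
\end{prop}

\begin{proof}
Let $dz$ be a translation-invariant holomorphic volume form on the chart $x_\infty=1$. For a quadratic form $q$, the form $q\,dz/F_t^3$ is regular on $\PP^6-Y_t$, since $2+7=3\cdot 3$. Integrating it over the tube around a cycle gives a homomorphism $I_{q,t}:H_5(Y_t)\to\CC$.

\begin{Claim}\label{claim-per}
For a suitable choice of orientations there is a constant $c\neq 0$ such that $\lim_{t\to 0}I_{q,t}(\delta_A)=c\,q(p_A)$ for all $q$ and all $A$.
\end{Claim}

By the Morse lemma with parameters, there are coordinates $w_1,\dots,w_6$ near $p_A$ in which $F_t=\sum w_i^2+t_A$. Write $q\,dz=g(w,t)\,dw$. Then $g(0,0)=j_A\,q(p_A)$, where $j_A^2$ is $2^6$ divided by the Hessian determinant of $F_0$ at $p_A$. The permutations of $\ZZ/7$ act transitively on the nodes, preserve $F_0$, and preserve $dz$ up to sign. So $j_A$ is independent of $A$ up to sign.

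The substitution $w=\sqrt{-t_A}\,v$ takes the vanishing sphere to the real unit sphere $S^5$, and gives
$$I_{q,t}(\delta_A)=\pm\int_{\Theta}\frac{g(\sqrt{-t_A}\,v,t)\,dv}{(\sum v_i^2-1)^3},$$
where $\Theta$ is a fixed tube around $S^5$. As $t\to 0$ this tends to $\pm\kappa j_A\,q(p_A)$, with $\kappa=\int_\Theta dv/(\sum v_i^2-1)^3$. For $r$ near $1$ the residue formula gives
$$\int_\Theta\frac{dv}{\sum v_i^2-r}=\pm\pi i\,\mathrm{vol}(S^5)\,r^2.$$
Differentiating twice in $r$ shows that $\kappa\neq 0$. The signs can be absorbed in the orientations of the $\delta_A$, which proves claim \ref{claim-per}.

Now take $q=y_iy_j$ with $i\neq j$. Then $q(p_A)$ is the coefficient of the pair $\{i,j\}$ in $[A]$. By the claim, any relation $\sum r_A\delta_A=0$ implies $\sum r_A[A]=0$, so the homomorphism is well defined. Its image has rank $21$ by lemma \ref{lem-basis}. On the other hand $V$ is an isotropic sublattice of a symplectic lattice of rank $42$, so it is free of rank at most $21$. Therefore the homomorphism is injective.
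\end{proof}

\begin{cor}\label{cor-lambda}
There are a set $S$ of $21$ triples and a class $\lambda\in V$ such that the $\delta_A$, $A\in S$, are linearly independent, and
$$2\lambda=\sum_{A\in S}a_A\delta_A,$$
where the $a_A$ are positive integers which are not all even. In particular, if $V_S$ denotes the span of the $\delta_A$ with $A\in S$, then $k\lambda\in V_S$ only when $k$ is even.
\end{cor}

\begin{proof}
Let $A_0=\{3,4,5\}$ and $S=(\cP-\{A_0\})\cup\{L\}$. By proposition \ref{prop-lattice}, the relation \eqref{eq-rel} holds among the vanishing cycles. It reads
$$2\delta_{A_0}=\sum_{A\in\cP-\cP'}\delta_A-2\sum_{A\in\cP'-\{A_0\}}\delta_A-3\delta_L.$$
Together with lemma \ref{lem-basis}, this shows that $V_S$ has rank $21$. Put
$$\lambda=\delta_{A_0}+2\sum_{A\in\cP'-\{A_0\}}\delta_A+2\delta_L.$$
Then $a_A=2$ for the five triples in $\cP'-\{A_0\}$, and $a_A=1$ for the other sixteen members of $S$.
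\end{proof}

\section{Elliptic Curves in Intermediate Jacobians}\label{sec-ell}

Fix small nonzero values of the coordinates $t_A$ with $A\notin S$. This defines a slice $T_S\subset T$, which is a polydisc with coordinates $t_A$, $A\in S$. The cubic at its center has exactly $21$ nodes, and its vanishing cycles span $V_S$. Put $T_S^*=T_S\cap T^*$. Our goal in this section is to find an arc through the center along which the intermediate Jacobian receives a map from an elliptic curve.

\begin{prop}\label{prop-arc}
There are an integer $m>0$ and a holomorphic map $\Delta\to T_S$, sending $0$ to the center and $\Delta^*$ into $T_S^*$, with the following property. For $u\in\Delta^*$, let $Y_u$ be the corresponding cubic, let $E_u=\CC^*/u^{2m\ZZ}$, and let $\gamma\in H_1(E_u)$ be the class of the unit circle. Then there are homomorphisms $f_u:E_u\to J(Y_u)$ such that the classes $[f_u]$ are locally constant on $\Delta^*$ and $f_{u*}\gamma=\lambda$.
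\end{prop}

\begin{proof}
We work on the universal cover of $T_S^*$, with coordinates $\ell_A=\frac{1}{2\pi i}\log t_A$. There the groups $H_5(Y_t)$ are all identified with one lattice $H$. The sublattice $V$ is isotropic of rank $21$, so by the Hodge-Riemann relations integration gives an isomorphism $V\otimes\CC\to H^{3,2}(Y_t)^*$. For $x\in H$, let $\varpi(x)\in V\otimes\CC$ be the vector with the same periods on $H^{3,2}(Y_t)$ as $x$. It depends holomorphically on $\ell$. The map $\varpi$ is the identity on $V$, and
$$J(Y_t)=(V\otimes\CC)/\varpi(H).$$
By \eqref{eq-PL}, increasing $\ell_A$ by $1$ adds $\epsilon\langle x,\delta_A\rangle\delta_A$ to $\varpi(x)$.

\begin{Claim}\label{claim-nilp}
For each $x\in H$, the function
$$\varpi(x)-\epsilon\sum_{A\in S}\langle x,\delta_A\rangle\,\ell_A\,\delta_A$$
extends holomorphically to $T_S$.
\end{Claim}

This is an elementary case of the nilpotent orbit theorem, and we recall the proof. The vectors $x-\varpi(x)$ annihilate $H^{3,2}(Y_t)$. So the Hodge-Riemann relations say that
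$$\langle x,\varpi(x')\rangle-\langle x',\varpi(x)\rangle=\langle x,x'\rangle,$$
and that the imaginary part of $Q(x)=\langle x,\varpi(x)\rangle$ has a fixed sign. Monodromy changes $Q(x)$ by integers. Hence, for the appropriate sign, $\exp(\pm2\pi iQ(x))$ is a bounded holomorphic function on $T_S^*$ without zeros. It extends to $T_S$ as a monomial in the $t_A$ times a unit. Thus $Q(x)$ is a linear form in the $\ell_A$ plus a holomorphic function on $T_S$. By polarization the same is true of every $\langle x',\varpi(x)\rangle$, and so of $\varpi(x)$. The linear form is determined by the monodromy. This proves claim \ref{claim-nilp}.

The $\delta_A$, $A\in S$, are independent, so we can choose $\mu\in H$ and $m>0$ with $\epsilon\langle\mu,\delta_A\rangle=m$ for all $A\in S$. By the claim,
$$\varpi(\mu)=m\sum_{A\in S}\big(\ell_A+h_A(t)\big)\delta_A$$
with $h_A$ holomorphic on $T_S$. The functions $t_A\exp(2\pi ih_A)$ are again coordinates near the center, and they have the same coordinate hyperplanes. Replacing $t_A$ by these and $\ell_A$ by $\ell_A+h_A$, and shrinking $T_S$, we may assume that
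$$\varpi(\mu)=m\sum_{A\in S}\ell_A\delta_A.$$

Define the arc by $t_A=u^{a_A}$, with $a_A$ as in corollary \ref{cor-lambda}. Writing $u=e^{2\pi i\sigma}$, we lift it by $\ell_A=a_A\sigma$. Along the lift we have
$$\varpi(\lambda)=\lambda,\qquad\varpi(\mu)=2m\sigma\,\lambda.$$
So the linear map $\CC\to V\otimes\CC$, $z\mapsto z\lambda$, induces a homomorphism
$$f_u:E_u=\CC/(\ZZ+2m\sigma\ZZ)\to J(Y_u).$$
It does not depend on the choice of $\sigma$, since $\lambda$ is single-valued. On homology it sends the generators $1$ and $2m\sigma$ to the locally constant classes $\lambda$ and $\mu$. The first of these generators is $\gamma$.
\end{proof}

\section{Cubic Fivefolds}\label{sec-five}

We now show that the homomorphisms just constructed are not Abel-Jacobi maps. Theorem \ref{thm-five} follows at once from the next result.

\begin{thm}\label{thm-nonalg}
After shrinking $\Delta$, for all but countably many $u\in\Delta^*$ no odd multiple of $[f_u]\in H^6(E_u\times Y_u)$ is algebraic.
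\end{thm}

\begin{proof}
Let $\cY\to\Delta$ be the family of cubics over the arc, with central fiber $Y_0$. Tate's Weierstrass equation with parameter $u^{2m}$ extends the curves $E_u$ to a family $\cE\to\Delta$ of plane cubics \cite[chapter V]{Si}. Its central fiber $E_0$ is an irreducible nodal cubic, and the vanishing cycle is $\gamma$. Shrink $\Delta$ so that \eqref{eq-van} applies to both families. Then
$$H_5(\cY)=H_5(Y_u)/V_S,\qquad H_1(\cE)=H_1(E_u)/\ZZ\gamma\cong\ZZ.$$
Let $\theta$ be a generator of $H^1(\cE)$. Its restriction to $E_u$ is a primitive class which vanishes on $\gamma$, so it is Poincar\'e dual to $\pm\gamma$. Let $W=\cE\times_\Delta\cY$, and define
$$\rho:H_6(W)\to H_5(\cY),\qquad\rho(z)=\pr_{\cY*}(\pr_\cE^*\theta\cap z).$$
We evaluate $\rho$ on a smooth fiber and on the central fiber.

On a smooth fiber, $\rho$ lets a correspondence act on $\pm\gamma$. Hence
\begin{equation}\label{eq-rho}
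\rho([f_u])=\pm f_{u*}\gamma=\pm\lambda\quad\text{in } H_5(Y_u)/V_S.
\end{equation}

On the central fiber, $\rho$ vanishes on all algebraic classes. Indeed, let $\nu:\PP^1\to E_0$ be the normalization. Every irreducible threefold $Z\subset E_0\times Y_0$ is the birational image of a threefold $Z'\subset\PP^1\times Y_0$. (If $Z$ lies over the node of $E_0$, take either of its two copies.) By the projection formula, $\rho([Z])$ is the image of $\pr_{\PP^1}^*\nu^*\theta\cap[Z']$. This is zero, because $H^1(\PP^1)=0$.

Now fix an integer $k$, and suppose that $k[f_u]$ is algebraic for uncountably many $u$. By lemma \ref{lem-spec}, for some $u\neq 0$ the class $k[f_u]$ is homologous in $W$ to an algebraic cycle on $E_0\times Y_0$. So $\rho(k[f_u])=0$, and \eqref{eq-rho} gives $k\lambda\in V_S$. By corollary \ref{cor-lambda}, $k$ is even. Thus each odd $k$ excludes only countably many $u$, and the theorem follows.
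\end{proof}

\begin{cor}\label{cor-five}
Let $Y$ be as in theorem \ref{thm-five}. Then no Abel-Jacobi map $u_\Gamma:B\to J(Y)$ is surjective with rationally connected general fiber. Moreover, a very general cubic fivefold has no universal cycle.
\end{cor}

\begin{proof}
The first statement follows from lemma \ref{lem-rc}. For the second, note that the class $[\mathrm{id}]$ on $J(Y)\times Y$ is not algebraic, since its pullback to $E\times Y$ is $[f]$. The intermediate Jacobians form a projective family over the space of smooth cubic fivefolds \cite{D}. So by lemma \ref{lem-spec} the class $[\mathrm{id}]$ is not algebraic for a very general cubic fivefold.
\end{proof}

\noindent\textbf{Remark.}
Some nonzero multiple of $[f]$ is algebraic. Indeed, every point of $J(Y)$ comes from an algebraically trivial cycle \cite{FT}, so by countability some Abel-Jacobi map $u_\Gamma:B\to J(Y)$ is surjective. Choose a smooth projective curve mapping to $E\times_{J(Y)}B$, of degree $e>0$ over $E$. Pulling $\Gamma$ back to this curve and pushing it forward to $E\times Y$ gives a cycle whose Abel-Jacobi map is $ef$.

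\section{Cubic Eightfolds}\label{sec-eight}

It remains to move the class $[f]$ from a product of two cubics to a single cubic. The construction loses a factor of $3$, which is harmless because our obstruction has order $2$.

\subsection{Joins}

Let $X_1=\{F(x)=0\}\subset\PP^{a+1}$ and $X_2=\{G(y)=0\}\subset\PP^{b+1}$ be smooth cubics, with $a,b\geq 0$ and $a+b$ even. Then
$$X=\{F(x)+G(y)=0\}\subset\PP^{a+b+3}$$
is a smooth cubic of dimension $n=a+b+2$. It contains every line joining a point of $X_1$ to a point of $X_2$.

\begin{lem}\label{lem-join}
There are homomorphisms
$$j:H^a(X_1)_0\otimes H^b(X_2)_0\to H^n(X)_0,\qquad r:H^n(X)\to H^{a+b}(X_1\times X_2),$$
both induced by algebraic correspondences with integer coefficients, such that $r(j(\alpha))=-3\alpha$ for all $\alpha$.
\end{lem}

\begin{proof}
The blowup of $\PP^{a+b+3}$ along the linear spaces $y=0$ and $x=0$ is a $\PP^1$-bundle over $\PP^{a+1}\times\PP^{b+1}$. We write its map to $\PP^{a+b+3}$ as $(x,y,[s:t])\mapsto[sx:ty]$. The cubic $X$ meets the two linear spaces transversally, along $X_1$ and $X_2$. So the blowup $\pi:\widetilde X\to X$ along $X_1\cup X_2$ is the smooth hypersurface
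$$s^3F(x)+t^3G(y)=0$$
in this bundle. Its exceptional divisors are
$$D_1=\{t=0\}=X_1\times\PP^{b+1},\qquad D_2=\{s=0\}=\PP^{a+1}\times X_2.$$
Let $p:R\to X_1\times X_2$ be the restriction of the $\PP^1$-bundle. The inclusion $\iota:R\to\widetilde X$ makes $R$ a smooth divisor, which meets each $D_i$ transversally along a copy of $X_1\times X_2$. The divisor of $F(x)$ on $\widetilde X$ is $R+3D_1$, and the line bundle of this divisor is pulled back from $\PP^{a+1}$. Hence $\OO(R)$ has degree $-3$ on the fibers of $p$. Define
$$j=\pi_*\iota_*p^*,\qquad r=p_*\iota^*\pi^*.$$

Let $\alpha\in H^a(X_1)_0\otimes H^b(X_2)_0$ and put $\beta=\iota_*p^*\alpha$. The restriction of $\beta$ to $D_1$ is the Gysin image of $\alpha$ in $X_1\times\PP^{b+1}$, which is zero. In the same way $\beta$ restricts to zero on $D_2$. So $\beta$ comes from
$$H^n(\widetilde X,D_1\cup D_2)=H^n(X,X_1\cup X_2).$$
In particular it is a pullback from $X$, and thus $\beta=\pi^*\pi_*\beta$. Therefore
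$$r(j(\alpha))=p_*\iota^*\iota_*p^*\alpha=p_*\big(c_1(\OO(R))\cup p^*\alpha\big)=-3\alpha.$$

Finally, if $h$ is the hyperplane class of $X$, then $j(\alpha)\cdot h^{n/2}=\alpha\cdot r(h^{n/2})$. The class $r(h^{n/2})$ is restricted from $\PP^{a+1}\times\PP^{b+1}$, so this number is zero. Hence $j(\alpha)$ is primitive.
\end{proof}

In particular $j$ is injective and takes Hodge classes to Hodge classes. If $j(\alpha)$ is algebraic, then so is $3\alpha$.

\subsection{Dimension Eight}

\begin{thm}\label{thm-eight}
Let $Y=\{F=0\}\subset\PP^6$ and $E=\{G=0\}\subset\PP^2$ be as in theorem \ref{thm-five}. Then the smooth cubic eightfold $X=\{F+G=0\}\subset\PP^9$ has a Hodge class $\xi\in H^8(X)_0$ of which no odd multiple is algebraic.
\end{thm}

\begin{proof}
Regard $[f]$ as an element of $H^5(Y)_0\otimes H^1(E)_0$, and let $\xi=j([f])$. If $k\xi$ is algebraic, then $3k[f]$ is algebraic by lemma \ref{lem-join}. So $k$ is even.
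\end{proof}

The counterexamples are not confined to cubics of this special shape.

\begin{cor}\label{cor-locus}
In the $120$-dimensional local deformation space of $X$ there is an irreducible analytic subset, of dimension at least $75$, whose very general member has a non-algebraic integral Hodge class of degree $8$.
\end{cor}

\begin{proof}
A cubic eightfold has $h^{5,3}=45$, and $h^{p,8-p}=0$ for $p>5$. So the locus where the flat continuation of $\xi$ remains a Hodge class is defined near $X$ by $45$ equations. Apply lemma \ref{lem-spec} to an irreducible component of this locus through $X$.
\end{proof}

\subsection{Higher Dimensions}

\begin{proof}[Proof of theorem \ref{mainthm}]
We show by induction on $k$ that there are a smooth cubic $X$ of dimension $n=8+2k$ and a lattice $M\subset H^n(X)_0$ of Hodge classes, of rank $2^k$, such that every algebraic class in $M$ lies in $2M$. For $k=0$ take $M=\ZZ\xi$, with $\xi$ as in theorem \ref{thm-eight}.

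Given $X$ and $M$, apply lemma \ref{lem-join} with $X_1=X$ and with $X_2\subset\PP^1$ the three points $y_0^3+y_1^3=0$. This gives a smooth cubic $X'$ of dimension $n+2$ and a lattice of primitive Hodge classes
$$M'=j\big(M\otimes H^0(X_2)_0\big)$$
of rank $2^{k+1}$. The product $X\times X_2$ is a disjoint union of three copies of $X$, and an element $\alpha$ of $M\otimes H^0(X_2)_0$ is a triple $(\xi_1,\xi_2,\xi_3)$ of elements of $M$ with sum zero. If $j(\alpha)$ is algebraic, then each $3\xi_i$ is algebraic. So $3\xi_i\in2M$, and hence $\xi_i\in 2M$. It follows that $j(\alpha)\in2M'$, which completes the induction.

No odd multiple of an element of $M-2M$ is algebraic. Moreover, the image of $M$ in the group of Hodge classes modulo algebraic classes surjects onto $M/2M\cong(\ZZ/2)^{2^k}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BO} O.~Benoist and J.~C. Ottem, \emph{Failure of the integral Hodge conjecture for threefolds of Kodaira dimension zero}, Comment. Math. Helv. \textbf{95} (2020), 27--35.

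\bibitem{Co} A.~Collino, \emph{The Abel-Jacobi isomorphism for the cubic fivefold}, Pacific J. Math. \textbf{122} (1986), 43--55.

\bibitem{CT} J.-L. Colliot-Th\'el\`ene, \emph{Cohomologie non ramifi\'ee dans le produit avec une courbe elliptique}, Manuscripta Math. \textbf{160} (2019), 561--565.

\bibitem{D} P.~Deligne, \emph{Les intersections compl\`etes de niveau de Hodge un}, Invent. Math. \textbf{15} (1972), 237--250.

\bibitem{EGS} P.~Engel, O.~de Gaay Fortman and S.~Schreieder, \emph{Matroids and the integral Hodge conjecture for abelian varieties}, arXiv:2507.15704.

\bibitem{FT} L.~Fu and Z.~Tian, \emph{2-cycles sur les hypersurfaces cubiques de dimension 5}, arXiv:1801.03995.

\bibitem{GHS} T.~Graber, J.~Harris and J.~Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. \textbf{16} (2003), 57--67.

\bibitem{Gw} T.~Gwena, \emph{Degenerations of cubic threefolds and matroids}, Proc. Amer. Math. Soc. \textbf{133} (2005), 1317--1323.

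\bibitem{IM} A.~Iliev and D.~Markushevich, \emph{The Abel-Jacobi map for a cubic threefold and periods of Fano threefolds of degree 14}, Doc. Math. \textbf{5} (2000), 23--47.

\bibitem{K} J.~Koll\'ar, \emph{Trento examples}, in Classification of irregular varieties, Lecture Notes in Math. 1515, Springer, 1992.

\bibitem{MT} D.~Markushevich and A.~Tikhomirov, \emph{The Abel-Jacobi map of a moduli component of vector bundles on the cubic threefold}, J. Algebraic Geom. \textbf{10} (2001), 37--62.

\bibitem{Sh} M.~Shen, \emph{Vanishing cycles under base change and the integral Hodge conjecture}, arXiv:1901.07091.

\bibitem{SK} T.~Shioda and T.~Katsura, \emph{On Fermat varieties}, T\^ohoku Math. J. \textbf{31} (1979), 97--115.

\bibitem{Si} J.~H. Silverman, \emph{Advanced topics in the arithmetic of elliptic curves}, Graduate Texts in Math. 151, Springer, 1994.

\bibitem{Vbook} C.~Voisin, \emph{Hodge theory and complex algebraic geometry I, II}, Cambridge University Press, 2002, 2003.

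\bibitem{V07} C.~Voisin, \emph{Some aspects of the Hodge conjecture}, Japan. J. Math. \textbf{2} (2007), 261--296.

\bibitem{V13} C.~Voisin, \emph{Abel-Jacobi map, integral Hodge classes and decomposition of the diagonal}, J. Algebraic Geom. \textbf{22} (2013), 141--174.

\bibitem{V15} C.~Voisin, \emph{Unirational threefolds with no universal codimension 2 cycle}, Invent. Math. \textbf{201} (2015), 207--237.

\bibitem{Z} S.~Zucker, \emph{The Hodge conjecture for cubic fourfolds}, Compositio Math. \textbf{34} (1977), 199--209.

\end{thebibliography}

\end{document}
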